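\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bd}{\mathbf d}
\newcommand{\br}{\mathbf r}
\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\begin{abstract}
We prove that spatial derivatives can regain their influence infinitely often along a single timeline approaching a spacelike vacuum singularity. We consider $T^2$-symmetric solutions on $T^3$ with nonzero twist which are invariant under the point inversion of $T^3$. For a residual set of smooth data in this class, with no smallness assumption, the locality hypothesis of Belinskii, Khalatnikov and Lifshitz fails on both symmetry orbits preserved by the inversion. We also construct an analytic solution which passes through infinitely many spike transitions on these two orbits and is local along every other timeline. The transitions converge to Lim's explicit solution. This proves the existence of the spike oscillations conjectured in \cite{AvELU05,LAGP09,HUL12}. The proof carries the indicial root method of \cite{Lei26,HV24} from the conformal boundary of de~Sitter space to a shrinking neighborhood of a singular point.
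\end{abstract}

\title{Failure of BKL Locality and Spike Oscillations at the Singular Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
This paper concerns spacelike singularities of solutions to the Einstein vacuum equations
\begin{equation}\label{eq:Einstein}
\operatorname{Ric}g=0
\end{equation}
in $3+1$ dimensions. The model for such a singularity is the Kasner family, indexed by $K\in\mathbb R$,
\begin{equation}\label{eq:Kasner}
g_K=-\mathrm dT^2+\sum_{i=1}^3T^{2p_i}(\mathrm dx^i)^2,\qquad
(p_1,p_2,p_3)=\frac{(-2K,\;2K+4,\;K^2+2K)}{K^2+2K+4}.
\end{equation}
Belinskii, Khalatnikov and Lifshitz (BKL) \cite{BKL70,BKL82} proposed that a general singularity is assembled from these metrics. Their picture has two parts. The singularity is \emph{oscillatory}: each timeline passes through infinitely many Kasner epochs. It is also \emph{local}: on the scale of the horizon the geometry becomes homogeneous, so that each timeline obeys the ordinary differential equations of a Bianchi model. We study the limits of the second part.

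\subsection{Locality}
Oscillation is a theorem for homogeneous solutions of Bianchi type IX \cite{Rin01}, and Berger and Moncrief \cite{BM00} transformed these into a finite-dimensional family of inhomogeneous solutions. Outside homogeneity, locality is mainly understood for singularities which do not oscillate, such as the stable big bangs of \cite{FRS23}. A precise conjecture in the oscillatory case is formulated in \cite{DdB08}.

The threat to locality comes from \emph{spikes}. A transition between Kasner epochs can be driven by a quantity which changes sign in space, and a narrow structure then forms around its zero set. Spikes were observed numerically in Gowdy spacetimes in \cite{BM93}, constructed in \cite{RW01}, and analyzed by Ringstr\"om \cite{Rin06,Rin09}. Li \cite{Li24} proved that a single BKL transition, together with spikes of low velocity, occurs for an open set of Gowdy data. In Gowdy symmetry, however, the Kasner exponents converge along every timeline \cite{Rin06}.

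The simplest inhomogeneous class in which oscillation is expected consists of the $T^2$-symmetric spacetimes with nonzero twist \cite{BIW01}. From simulations in this class, Andersson, van Elst, Lim and Uggla \cite{AvELU05} and Lim, Andersson, Garfinkle and Pretorius \cite{LAGP09} conjectured that spikes recur without end, so that locality fails along certain timelines. To our knowledge this has remained open; see the discussion in \cite{Buc25}. We prove it in the class where a discrete symmetry holds the spikes in place. The precise statement is Theorem~\ref{thm:generic}.

\begin{theorem}[Failure of locality, rough version]
Consider smooth $T^2$-symmetric vacuum spacetimes on $T^3$ with nonzero twist which are invariant under the point inversion of $T^3$. For a residual set of initial data, the normalized spatial derivatives of the solution do not tend to zero at the singularity, on the horizon scale around either of the two orbits preserved by the inversion.
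\end{theorem}

\subsection{Spike oscillations}
Lim \cite{Lim08} found an explicit inhomogeneous Gowdy solution which describes a single spike transition between two Kasner states. Heinzle, Uggla and Lim \cite{HUL12} concatenated such solutions formally into infinite chains, which they called \emph{spike oscillations}, and proposed these as the correction to the BKL picture. Our second result realizes an infinite chain by one solution of \eqref{eq:Einstein}. The precise statement is Theorem~\ref{thm:spikes}.

\begin{theorem}[Spike oscillations, rough version]
The above class contains a real analytic solution with the following behavior at the singularity.
\begin{enumerate}
\item On each of the two distinguished orbits, the solution follows a periodic sequence of three Kasner states. One transition in each period converges smoothly to Lim's spike solution.
\item Along every other timeline, the solution oscillates and is local.
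\end{enumerate}
\end{theorem}

\begin{remark}[Scope]
Genericity refers to Baire category within the symmetric class. We prove nothing about generic data without the inversion symmetry. We identify the shape of the spikes only for the solution of the second theorem. Both results concern exceptional timelines, and they are compatible with locality along almost every timeline.
\end{remark}

\subsection{Method of proof and outline}
Leimbacher \cite{Lei26}, following Hintz and Vasy \cite{HV24}, determines the behavior of a metric at the conformal boundary of de~Sitter space from two separate ingredients. One is an estimate whose exponential loss does not depend on the number of commuted derivatives. The other is the list of indicial roots of the linearized operator. There, the gauge is chosen so that no root corresponds to growth.

We use the same two ingredients to prove an instability. On a region which shrinks with the horizon, every spatial derivative gains a fixed exponential factor. Finitely many derivatives therefore overcome the fixed loss, and finitely many indicial roots decide the behavior near a Kasner state. We use these roots twice.
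\begin{enumerate}
\item For all but countably many $K$, the only neutral root comes from varying $K$. Hence a local solution cannot drift along the Kasner family. The inversion symmetry suppresses the curvature transitions, and it follows that a local solution converges to a Kasner state with $|K|\geq2$.
\item Every such state has a positive root. Hence convergence occurs only for a meager set of data.
\end{enumerate}
For the second theorem, we find a family of inhomogeneous solutions governed by four ordinary differential equations and apply a shooting argument.

Section~\ref{se:analysis} introduces the equations and function spaces. Section~\ref{se:generic} proves Theorem~\ref{thm:generic}, and Section~\ref{se:spikes} proves Theorem~\ref{thm:spikes}.

\section{Analysis}\label{se:analysis}
\subsection{Domain}
A $T^2$-symmetric vacuum metric on $T^3=S^1_\theta\times T^2_y$, with $S^1=\mathbb R/2\pi\mathbb Z$, has the following form in areal coordinates \cite{BCIM97}:
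\begin{equation}\label{eq:metric}
\begin{aligned}
g={}&e^{2(\nu-U)}(-\alpha\,\mathrm dt^2+\mathrm d\theta^2)
+e^{2U}\big(\mathrm dy^1+A\,\mathrm dy^2+(G+AH)\mathrm d\theta\big)^2\\
&+t^2e^{-2U}(\mathrm dy^2+H\,\mathrm d\theta)^2 .
\end{aligned}
\end{equation}
All coefficients depend only on $(t,\theta)$. After a constant linear change of the $y^i$, one twist constant vanishes. We assume that the other one, $\mathsf c$, is nonzero. The functions $G$ and $H$ decouple, and are recovered from $\partial_tH=\mathsf c\,t^{-3}\sqrt\alpha\,e^{2\nu}$ and $\partial_tG=-A\,\partial_tH$.

We also assume that all coefficients are even in $\theta$. Then $(\theta,y)\mapsto(-\theta,-y)$ is an isometry, and it preserves the two orbits $\theta=0$ and $\theta=\pi$. We pose data at $t=1$ and set $\tau=-\log t$.

We use the following global existence result.

\begin{theorem}[\cite{BCIM97,IW03}]\label{thm:global}
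The maximal globally hyperbolic development of smooth $T^2$-symmetric vacuum data on $T^3$ is covered by areal coordinates with $t\in(t_0,\infty)$. If the development is not flat, then $t_0=0$.
\end{theorem}

\subsection{Normalized variables}
Let $\epsilon=t\sqrt\alpha$ and $X=\epsilon\,\partial_\theta$. The vector fields $\partial_\tau\pm X$ are null on the quotient by $T^2$. Set
\[
k=2\partial_\tau U,\quad p=2XU,\quad a=e^{2U+\tau}\partial_\tau A,\quad b=e^{2U+\tau}XA,\quad
Z=\frac{\mathsf c^2\alpha e^{2\nu}}{2t^2},
\]
and write $\bu=(k,p,a,b)$ and $E=k^2+p^2+a^2+b^2$. These variables are normalized by the expansion rate of the orbits, as is customary for this class \cite{vEUW02}. The equations of \cite{BCIM97} become
\begin{equation}\label{eq:system}
\partial_\tau\bu=JX\bu+F(\bu,Z),\qquad
\partial_\tau Z=\big(2+Z-\tfrac12E\big)Z,\qquad
\partial_\tau\epsilon=(Z-1)\epsilon,
\end{equation}
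where $J(k,p,a,b)=(p,k,b,a)$ and
\[
F=\big(Zk+a^2-b^2,\ \ (Z-1)p,\ \ (Z-1-k)a+pb,\ \ (Z+k)b-pa\big).
\]
The equations for $k$ and $a$ are the wave equations for $U$ and $A$. Those for $p$ and $b$ follow from $[\partial_\tau,X]=(Z-1)X$. The last two equations restate $\partial_\tau\log\alpha=2Z$ and $-\partial_\tau\nu=\frac14E+\frac12Z$. There is one constraint, which is propagated by \eqref{eq:system}:
\begin{equation}\label{eq:constraint}
XZ=-(kp+ab)Z .
\end{equation}
In terms of $V=k+ib$ and $W=p+ia$, the equation for $\bu$ reads
\begin{equation}\label{eq:complex}
\begin{aligned}
(\partial_\tau-ib)V&=(X-ia)W+ZV,\\
(\partial_\tau-ib)W&=(X-ia)V+(Z-1)W.
\end{aligned}
\end{equation}

The symmetry says that $k,a,Z,\epsilon$ are even and $p,b$ are odd. Conversely, a solution of \eqref{eq:system} and \eqref{eq:constraint} with these parities and with $\epsilon,Z>0$ determines a vacuum metric \eqref{eq:metric}. The functions $U$ and $A$ are periodic because their $\theta$-derivatives are odd.

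Let $\be_1,\dots,\be_4$ be the standard basis of $\mathbb R^4$. The Kasner metric \eqref{eq:Kasner} corresponds to $\bu=K\be_1$ and $Z=0$.

\begin{definition}[Initial data]
We denote by $\mathscr D$ the set of smooth data $(\bu,\epsilon,Z)$ at $\tau=0$ which have the above parities, satisfy $\epsilon,Z>0$ and \eqref{eq:constraint}, and have a non-flat development. It carries the $C^\infty$ topology.
\end{definition}

Since $kp+ab$ is odd, \eqref{eq:constraint} determines a periodic function $Z$ from $\bu$, $\epsilon$ and the value of $Z$ at $\theta=0$. Thus $\mathscr D$ is homeomorphic to an open subset of a Fr\'echet space, and it is a Baire space.

By Theorem~\ref{thm:global}, every element of $\mathscr D$ has a solution on $[0,\infty)\times S^1$. By Cauchy stability in both time directions, evolution up to any finite time is a homeomorphism from $\mathscr D$ onto an open set of data at that time.

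\subsection{Coordinates on the horizon scale}
Given $\theta_0$, we lift the solution to $\theta\in\mathbb R$ and put
\[
\xi=\int_{\theta_0}^\theta\frac{\mathrm d\theta'}{\epsilon(\tau,\theta')},\qquad\text{so that}\quad X=\partial_\xi .
\]
In a Kasner metric, the horizon of the timeline $\theta_0$ is the region $|\xi|\le1$.

\begin{definition}[Locality]
Set $\Gamma_{\theta_0}(\tau)=\sup_{|\xi|\le2}|X\bu|$. The solution is \emph{local at $\theta_0$} if $\Gamma_{\theta_0}(\tau)\to0$ as $\tau\to\infty$.
\end{definition}

The other common normalization uses the mean curvature of the slices. Its ratio to the expansion rate of the orbits is
\begin{equation}\label{eq:vartheta}
\vartheta=1+\tfrac12k+\tfrac14E+\tfrac12Z\geq\tfrac34 .
\end{equation}
The two normalizations are comparable wherever $\vartheta$ is bounded.

Until the end of Section~\ref{se:generic} we take $\theta_0=0$, work in the coordinates $(\tau,\xi)$, and write $\partial=\partial_\xi$, $\Gamma=\Gamma_0$ and $z=Z|_{\xi=0}$. Equations \eqref{eq:system} and \eqref{eq:constraint} become
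\begin{equation}\label{eq:local}
\begin{gathered}
(\partial_\tau+w\partial)\bu=J\partial\bu+F(\bu,Z),\qquad z'=\big(2+z-\tfrac12E|_{\xi=0}\big)z,\\
w=\xi-\int_0^\xi Z,\qquad Z=z\exp\Big(-\int_0^\xi(kp+ab)\Big).
\end{gathered}
\end{equation}
A prime denotes the $\tau$-derivative of a function of $\tau$ alone.

\subsection{Function spaces}
On $\mathbb R^4$ we use the norm $|\bv|=\max\{|v_1\pm v_2|,|v_3\pm v_4|\}$. The four combinations appearing here diagonalize $J$. We write $\|\cdot\|$ for the supremum norm on $[-2,2]$, and $\|\bv\|_m=\sum_{j\le m}\|\partial^j\bv\|$.

The space $\mathcal X^m$ consists of the $C^m$ maps $[-2,2]\to\mathbb R^4$ whose first and third components are even and whose other two are odd. Differential inequalities for Lipschitz functions of $\tau$ are understood to hold almost everywhere.

\section{Gauge-fixed Einstein equation and failure of locality}\label{se:generic}
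The aim of this section is the following result.

\begin{theorem}[Failure of locality]\label{thm:generic}
There is a residual set $\mathscr G\subset\mathscr D$ such that, for all data in $\mathscr G$ and $\theta_0\in\{0,\pi\}$,
\[
\limsup_{\tau\to\infty}\Gamma_{\theta_0}(\tau)>0 .
\]
Moreover, one of the following holds.
\begin{enumerate}
\item There is a sequence $\tau_j\to\infty$ along which $\vartheta(\tau_j,\theta_0)$ is bounded and $\Gamma_{\theta_0}(\tau_j)$ is bounded away from zero.
\item $\vartheta(\tau,\theta_0)\to\infty$ as $\tau\to\infty$.
\end{enumerate}
\end{theorem}

In case (1), locality fails in both normalizations. In case (2), the Weingarten map divided by its trace converges along the timeline to $\operatorname{diag}(0,0,1)$, so the oscillatory part of the BKL picture fails there as well. We do not know whether case (2) occurs.

The linearization of \eqref{eq:local} at $\bu=K\be_1$, $z=0$ is
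\begin{equation}\label{eq:linear}
\partial_\tau\bv=\mathcal A\bv+Kz\,\be_1,\qquad z'=\big(2-\tfrac12K^2\big)z,
\end{equation}
where
\[
\mathcal A=(J-\xi)\partial+D,\qquad D=\operatorname{diag}(0,\,-1,\,-1-K,\,K).
\]
On polynomials in $\xi$, the term $J\partial$ lowers the degree. Hence $\mathcal A$ is triangular, and its diagonal entry at $\xi^j\be_i$ is $D_{ii}-j$. We call these numbers, together with $2-\frac12K^2$, the \emph{indicial roots}. A root $\lambda$ corresponds to the behavior $e^{\lambda\tau}$. The roots allowed by parity are
\begin{equation}\label{eq:roots}
\begin{array}{ll}
k:\ \ 0,\,-2,\,-4,\dots\qquad\qquad & a:\ \ -1-K,\,-3-K,\dots\\[2pt]
p:\ \ -2,\,-4,\dots & b:\ \ K-1,\,K-3,\dots\\[2pt]
z:\ \ 2-\tfrac12K^2. &
\end{array}
\end{equation}
We call $K$ \emph{regular} if it is not an odd integer and $K\neq\pm2$. In that case $0$ occurs exactly once in \eqref{eq:roots}.

\subsection{Estimates near a Kasner state}
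In the first estimate, the loss $|K|+1$ does not depend on the number of derivatives.

\begin{lemma}[Top order estimate]\label{le:top}
Suppose that $(\partial_\tau+w\partial)\bv=J\partial\bv+D\bv+\br$ on $|\xi|\le2$, and that $|w-\xi|\le\frac12$. Then for every $m$,
\[
\frac{\mathrm d}{\mathrm d\tau}\|\partial^m\bv\|\le(|K|+1-m)\|\partial^m\bv\|+\|\partial^m\br\|+\big\|[\partial^m,w-\xi]\,\partial\bv\big\| .
\]
\end{lemma}

\begin{proof}
Differentiating the equation gives
\[
\big(\partial_\tau+(w-J)\partial\big)\partial^m\bv=(D-m)\partial^m\bv+\partial^m\br-[\partial^m,w-\xi]\,\partial\bv .
\]
The combinations $v_1\pm v_2$ and $v_3\pm v_4$ are transported with speeds $w\mp1$. These speeds point outward at $\xi=2$ and at $\xi=-2$, so backward characteristics stay in $[-2,2]$. If $f_\pm$ denotes either pair of combinations, then $D$ acts by
\begin{equation}\label{eq:Dchar}
f_\pm\mapsto-\tfrac12f_\pm+\sigma f_\mp,
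\end{equation}
with $\sigma=\frac12$ for the first pair and $\sigma=-K-\frac12$ for the second. Thus $D$ has norm at most $|K|+1$. Integration along characteristics proves the claim.
\end{proof}

Let $S(\tau)$ be the semigroup generated by $\mathcal A$. No boundary conditions are needed, and $S(\tau)$ acts on every $\mathcal X^m$. The next lemma shows that the indicial roots govern it even on continuous functions. Its first step is a familiar compactness property of hyperbolic systems in one dimension; compare \cite{NRL86}.

\begin{lemma}[Exponential dichotomy]\label{le:dichotomy}
Let $K$ be regular. There is a bounded functional $\ell$ on $\mathcal X^0$ with $\ell(\be_1)=1$ and $\ell\circ S(\tau)=\ell$. Its kernel has an invariant splitting $\mathcal Y_s\oplus\mathcal Y_u$ with $\dim\mathcal Y_u<\infty$, and for some $c,C>0$ and all $\tau\geq0$,
\[
\|S(\tau)|_{\mathcal Y_s}\|+\|S(-\tau)|_{\mathcal Y_u}\|\le Ce^{-c\tau}.
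\]
\end{lemma}

\begin{proof}
Write $\mathcal A=\mathcal A_0+B$, where $B$ is the part $f_\pm\mapsto\sigma f_\mp$ of \eqref{eq:Dchar}. The semigroup of $\mathcal A_0$ is
\[
(S_0(\tau)f)_\pm(\xi)=e^{-\tau/2}f_\pm\big(\pm1+(\xi\mp1)e^{-\tau}\big).
\]
It has norm at most $e^{-\tau/2}$ on every $\mathcal X^m$. Let $S_1(\tau)=\int_0^\tau S_0(\tau-s)BS_0(s)\,\mathrm ds$. Then
\[
(S_1(\tau)f)_+(\xi)=\sigma e^{-\tau/2}\int_0^\tau f_-\big(-1+2e^{-s}+(\xi-1)e^{-\tau}\big)\,\mathrm ds,
\]
and similarly for the other sign. The argument of $f_-$ has nonvanishing derivative in $s$. A $\xi$-derivative can therefore be converted into an $s$-derivative and integrated by parts. Hence $S_1(\tau)$ maps $\mathcal X^m$ to $\mathcal X^{m+1}$, uniformly for $\tau\le1$. By Duhamel's formula, the same is true of
\[
R:=S(1)-S_0(1)=S_1(1)+\int_0^1S(1-s)BS_1(s)\,\mathrm ds .
\]

In particular, $R$ is compact on $\mathcal X^0$. The spectrum of $S(1)$ in $\{|\mu|>e^{-1/2}\}$ thus consists of isolated eigenvalues of finite multiplicity. If $\mu$ lies in this region and $(\mu-S(1))\bv=\mathbf g$ is smooth, then $\bv=(\mu-S_0(1))^{-1}(R\bv+\mathbf g)$ is smooth by iteration. So the corresponding generalized eigenvectors are smooth.

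Let $\mathcal Y$ be the sum of the generalized eigenspaces with $|\mu|\geq1$. It is finite-dimensional, and $S(-n)$ grows at most polynomially on it. For $m\geq|K|+3$ and $\bv\in\mathcal Y$, Lemma~\ref{le:top} with $w=\xi$ gives
\[
\|\partial^m\bv\|\le e^{-2n}\|\partial^mS(-n)\bv\|\longrightarrow0\qquad(n\to\infty).
\]
Thus $\mathcal Y$ consists of polynomials, on which the eigenvalues of $\mathcal A$ are the real numbers listed in \eqref{eq:roots}. Since $K$ is regular, the only spectrum of $S(1)$ on the unit circle is the simple eigenvalue $1$, with eigenvector $\be_1$. The spectral projections of $S(1)$ commute with $S(\tau)$ and give $\ell$, $\mathcal Y_s$ and $\mathcal Y_u$.
\end{proof}

We measure the distance of a solution from the Kasner family by
\[
n(\tau)=\|\bu-k(\tau,0)\be_1\|+z .
\]

\begin{lemma}[No drift]\label{le:drift}
Let $K$ be regular. There are $\delta,C>0$ such that any solution of \eqref{eq:local} with $\|\bu-K\be_1\|_1+z\le\delta$ on an interval $[\tau_1,\tau_2]$, of any length, satisfies
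\[
|k(\tau_2,0)-k(\tau_1,0)|\le C\big(n(\tau_1)+n(\tau_2)\big).
\]
\end{lemma}

\begin{proof}
Put $\bv=\bu-K\be_1$. Then $\partial_\tau\bv=\mathcal A\bv+Kz\be_1+\br$, where
\[
\br=(\xi-w)\partial\bu+\big(Zk-zK+a^2-b^2,\ Zp,\ (Z-v_1)a+pb,\ (Z+v_1)b-pa\big).
\]
We have $|\xi-w|+Z\le Cz$, $|Z-z|\le C\delta z$ and $|\partial\bu|\le\delta$. Consequently $\|\br\|\le C\delta n$, with no loss of derivatives. Also $z'=(2-\frac12K^2)z+O(\delta n)$, and $2-\frac12K^2\neq0$.

The quantity $n$ is comparable to $\|\bv-\ell(\bv)\be_1\|+z$. We apply Duhamel's formula forward from $\tau_1$ on the stable components and backward from $\tau_2$ on the unstable ones. By Lemma~\ref{le:dichotomy},
\[
n(\tau)\le Ce^{-c(\tau-\tau_1)}n(\tau_1)+Ce^{-c(\tau_2-\tau)}n(\tau_2)+C\delta\int_{\tau_1}^{\tau_2}e^{-c|\tau-s|}n(s)\,\mathrm ds .
\]
For small $\delta$, integrating in $\tau$ gives $\int_{\tau_1}^{\tau_2}n\le C(n(\tau_1)+n(\tau_2))$. The lemma follows, since $|\ell(\bv)'|=|Kz+\ell(\br)|\le Cn$ and $|\ell(\bv)-v_1(\tau,0)|\le Cn$.
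\end{proof}

We call a solution \emph{quiescent with limit $K$} if $\|\bu-K\be_1\|_1+z\to0$ as $\tau\to\infty$.

\begin{lemma}[Higher regularity]\label{le:regularity}
If a solution is quiescent with limit $K$, then $|K|\geq2$, and $\|\bu-K\be_1\|_m\to0$ for every $m$.
\end{lemma}

\begin{proof}
We have $z>0$, $z\to0$ and $z'/z\to2-\frac12K^2$. Hence $|K|\geq2$.

Let $\bv=\bu-K\be_1$ and $\delta(\tau)=\|\bv\|_1+z$, and take $m\geq|K|+3$. At late times, the standard interpolation estimates for products and compositions give $\|Z\|_m\le C_mz(1+\|\bv\|_m)$ and
\[
\|\partial^m(F-D\bv)\|+\|[\partial^m,w-\xi]\,\partial\bv\|\le C_m\delta\,(1+\|\partial^m\bv\|).
\]
Lemma~\ref{le:top} now yields $\|\partial^m\bv\|'\le-\|\partial^m\bv\|+C_m\delta$ at late times. Therefore $\|\partial^m\bv\|\to0$.
\end{proof}

\subsection{Local solutions are quiescent}
In this subsection $k$, $a$, $E$ and $\vartheta$ are evaluated at $\xi=0$ unless stated otherwise. There $p=b=w=0$, so \eqref{eq:local} gives
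\begin{equation}\label{eq:center}
k'=zk+a^2+\partial p,\qquad a'=(z-1-k)a+\partial b,\qquad z'=\big(2+z-\tfrac12E\big)z .
\end{equation}
The terms $\partial p$ and $\partial b$ are $O(\Gamma)$. Without them, \eqref{eq:center} describes a Kasner metric in a rotating frame. From \eqref{eq:vartheta} and \eqref{eq:center} we compute
\begin{equation}\label{eq:thetaprime}
\vartheta'=z\vartheta+\tfrac12\big((k+1)\partial p+a\,\partial b\big)=z\vartheta+O(\Gamma\sqrt\vartheta).
\end{equation}
For $i=1,2$, the function $\Lambda_i=(k-i)/\vartheta$ therefore satisfies
\begin{equation}\label{eq:Lambda}
\Lambda_i'=\frac{a^2+iz+O(\Gamma)}{\vartheta},\qquad|\Lambda_i|\le C\vartheta^{-1/2}.
\end{equation}

\begin{proposition}\label{prop:converge}
Suppose that $\Gamma(\tau_j)\to0$ for every sequence $\tau_j\to\infty$ along which $\vartheta$ is bounded. Then either the solution is quiescent, or $\vartheta\to\infty$.
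\end{proposition}

\begin{proof}
\underline{Step 1. Setting up a crossing.}
We claim that $\Lambda=\Lambda_i$ converges for $i=1,2$. Suppose it does not. On the Kasner family, $\Lambda=4(K-i)/(K^2+2K+4)$ takes each value at most twice. Only countably many $K$ are not regular. So we can choose $\lambda\neq0$ strictly between $\liminf\Lambda$ and $\limsup\Lambda$ such that every Kasner state with $\Lambda=\lambda$ is regular.

For each small $\eta>0$ there are intervals $[s_j,s_j^*]$, with $s_j\to\infty$, on which $|\Lambda-\lambda|\le\eta$ and
\begin{equation}\label{eq:crossing}
\Lambda(s_j)=\lambda+\eta,\qquad\Lambda(s_j^*)=\lambda-\eta .
\end{equation}
By \eqref{eq:Lambda}, $(k,a,z)$ is bounded on these intervals, independently of $\eta$. By hypothesis, $\Gamma\le\gamma_j$ on $[s_j,s_j^*]$ for some positive $\gamma_j\to0$. With $q=a^2+z$ we obtain
\begin{equation}\label{eq:almostmonotone}
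\Lambda'\geq cq-C\gamma_j\qquad\text{on }[s_j,s_j^*].
\end{equation}
In particular $s_j^*-s_j\geq\eta/(C\gamma_j)$.

\underline{Step 2. The crossing stays near one Kasner state.}
By \eqref{eq:almostmonotone}, the integral of $q$ over a subinterval of length $L$ is at most $C(\eta+L\gamma_j)$. Since $q'$ is bounded, the case $L=1$ gives $q\le C\sqrt\eta$ on $[s_j,s_j^*]$ for large $j$.

If $\eta$ is small, $(k,a,z)$ is therefore close to the finite set of Kasner states with $\Lambda=\lambda$. By connectedness it stays close to a single one. After passing to a subsequence, this state $K$ does not depend on $j$. Moreover
\begin{equation}\label{eq:oscillation}
\|\bu-k\be_1\|_1\le|a|+C\Gamma .
\end{equation}
We fix $\eta$ so small that Lemma~\ref{le:drift} applies on $[s_j,s_j^*]$ for all large $j$.

\underline{Step 3. Contradiction.}
Take $L_j=\gamma_j^{-1/2}$, so that $2L_j<s_j^*-s_j$ for large $j$. The average of $q$ over any subinterval of length $L_j$ tends to zero. Hence there are times
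\[
\tau_{1,j}\in[s_j,s_j+L_j],\qquad\tau_{2,j}\in[s_j^*-L_j,s_j^*]
\]
at which $q\to0$. By \eqref{eq:oscillation}, also $n\to0$ at these times. Lemma~\ref{le:drift} gives $k(\tau_{2,j})-k(\tau_{1,j})\to0$, and so $\Lambda(\tau_{2,j})-\Lambda(\tau_{1,j})\to0$. On the other hand, \eqref{eq:crossing} and \eqref{eq:almostmonotone} give
\[
\Lambda(\tau_{1,j})-\Lambda(\tau_{2,j})\geq2\eta-2CL_j\gamma_j\longrightarrow2\eta .
\]
This contradiction proves the claim.

\underline{Step 4. Conclusion.}
The function $1/\vartheta=\Lambda_1-\Lambda_2$ converges. If its limit is zero, then $\vartheta\to\infty$. Otherwise $\vartheta$ is bounded, so $\Gamma\to0$, and $k=1+\vartheta\Lambda_1$ converges. By \eqref{eq:Lambda}, $\int_\tau^{\tau+1}q\to0$. Since $q'$ is bounded, $q\to0$. The solution is then quiescent by \eqref{eq:oscillation}.
\end{proof}

\begin{lemma}\label{le:Taub}
If $\Gamma\to0$, then $\vartheta$ does not tend to infinity.
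\end{lemma}

\begin{proof}
Suppose that $\Gamma\to0$ and $\vartheta\to\infty$. By \eqref{eq:center},
\[
E'=2zE-2a^2+O(\Gamma\sqrt E).
\]
At late times, $E\le6$ forces $z$ to be large. Hence $E'>0$ whenever $E=6$. The inequality $E\le6$ cannot hold on a half-line, because then $z'\geq z(z-1)$ and $z$ would blow up. Thus $E>6$ from some time on.

By \eqref{eq:thetaprime}, at late times
\[
\big(\log(z/\vartheta)\big)'=2-\tfrac12E+O(\Gamma)\le-\tfrac12 .
\]
So $z=o(\vartheta)$ and $E=(4+o(1))\vartheta$. It follows that eventually $z'\le-z$, and so $z\le Ce^{-\tau}$. Now \eqref{eq:thetaprime} gives $(\sqrt\vartheta)'\le\frac12z\sqrt\vartheta+o(1)$, whence $\sqrt\vartheta=o(\tau)$.

Since $p$ and $b$ are odd, on $|\xi|\le2$ we have $|kp+ab|\le C\Gamma(\sqrt\vartheta+\Gamma)=o(\tau)$. The formula for $Z$ in \eqref{eq:local} then gives $\|Z\|\le Ce^{-\tau/2}$.

Finally, adding and subtracting the equations \eqref{eq:complex} yields
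\[
\big(\partial_\tau+(w\mp1)\partial\big)(V\pm W)=\big(i(b\mp a)+Z-\tfrac12\big)(V\pm W)+\tfrac12(V\mp W).
\]
At late times the characteristics point outward at both ends of $[-2,2]$. Hence $M=\max_\pm\|V\pm W\|$ satisfies $M'\le\|Z\|M$, and $M$ is bounded. Then $E$ and $\vartheta$ are bounded, a contradiction.
\end{proof}

\subsection{Instability of quiescence: proof of Theorem \ref{thm:generic}}
\begin{proposition}\label{prop:unstable}
Let $|K|\geq2$. There are $m\in\mathbb N$ and $\delta>0$ such that, for every $T\geq0$, the set
\[
\mathscr F_{K,T}=\big\{\text{data in }\mathscr D:\ \|\bu-K\be_1\|_{m+1}+z\le\delta\ \text{ for all }\tau\geq T\big\}
\]
is closed and has empty interior.
\end{proposition}

\begin{proof}
The set is closed by Cauchy stability. Fix $m\geq|K|+3$, and let $\delta$ be small enough that $\|Z\|\le\frac14$ for $\tau\geq T$ on $\mathscr F_{K,T}$.

By \eqref{eq:roots}, the largest indicial root is $\mu=|K|-1\geq1$. It belongs to the monomial
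\[
\bd_*=\xi\,\be_4\quad\text{if }K\geq2,\qquad\qquad\bd_*=\be_3\quad\text{if }K\le-2 .
\]
All other roots are at most $\mu-1$.

\underline{Step 1. The difference of two solutions.}
Take two solutions in $\mathscr F_{K,T}$, each written in its own coordinate $\xi$. Put $\bd=\tilde\bu-\bu$ and $\zeta=\tilde z-z$. For $\tau\geq T$, equation \eqref{eq:local} gives
\[
(\partial_\tau+w\partial)\bd=J\partial\bd+D\bd+K\zeta\be_1+\br,\qquad\zeta'=\big(2-\tfrac12K^2\big)\zeta+r,
\]
where
\[
\|\br\|_m+|r|\le C\delta\,(\|\bd\|_m+|\zeta|),\qquad\|w-\xi\|_m\le C\delta .
\]
Indeed, $\br$ consists of differences of terms which vanish to second order at the Kasner state, together with $(w-\tilde w)\partial\tilde\bu$. The last term is controlled because $\|\partial\tilde\bu\|_m\le\delta$.

For $j<m$, let $c_{ij}=\partial^jd_i(\tau,0)$ be the Taylor coefficients allowed by parity. Since $w(\tau,0)=0$,
\[
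c_{ij}'=(D_{ii}-j)c_{ij}+(J\partial^{j+1}\bd)_i\big|_{\xi=0}+K\zeta\,\partial^j(\be_1)_i+O\big(\delta(\|\bd\|_m+|\zeta|)\big).
\]
The third term on the right is present only for $i=1$ and $j=0$.

\underline{Step 2. An invariant cone.}
Let $L\geq1$, and consider the quantities
\[
L^j|c_{ij}|\quad(j<m),\qquad L|\zeta|,\qquad L^m\|\partial^m\bd\| .
\]
Let $y$ be the one which belongs to $\bd_*$, and let $y_s$ be the sum of all the others. By Taylor's formula, $y+y_s$ is equivalent to $\|\bd\|_m+|\zeta|$, with constants depending on $L$.

With these weights, each off-diagonal linear term in Step 1 gains a factor $1/L$. We estimate $\|\partial^m\bd\|$ by Lemma~\ref{le:top}, in which the rate is at most $-2$. This gives
\[
y'\geq\mu y-\eta(y+y_s),\qquad y_s'\le(\mu-1)y_s+\eta(y+y_s),\qquad\eta=\frac CL+C_L\delta .
\]
Choose first $L$ and then $\delta$ so that $\eta\le\frac14$. Then
\[
(y-y_s)'\geq\big(\mu-\tfrac12\big)(y-y_s).
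\]
Since $y$ is bounded, we conclude that $y\le y_s$ for all $\tau\geq T$.

\underline{Step 3. The perturbation.}
Fix a solution in $\mathscr F_{K,T}$. For $\tau\geq T$ we have $w(\tau,2)>0$, so timelines leave the arc $|\xi|\le2$ and never enter it. Along the timelines inside the arc, $\epsilon$ decays at least like $e^{-3\tau/4}$. Hence the $\theta$-length of the arc tends to zero, and at some time $T'\geq T$ it is less than $2\pi$.

Extend $\bd_*$ from this arc to a smooth function on $S^1$ with the required parities. At time $T'$, replace $\bu$ by $\bu+s\bd_*$, keep $\epsilon$ and $z$, and define $Z$ by \eqref{eq:constraint}. For small $s$ these data arise from elements of $\mathscr D$, which converge to the original data as $s\to0$. For $s\neq0$ we have $y>0=y_s$ at time $T'$. By Step 2, the perturbed data do not lie in $\mathscr F_{K,T}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
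Let $\delta_K$ be the constant in Proposition~\ref{prop:unstable}. Cover $\{|K|\geq2\}$ by countably many intervals $\{|K-K_l|<\frac12\delta_{K_l}\}$ with $|K_l|\geq2$. By Lemma~\ref{le:regularity}, every quiescent solution lies in $\mathscr F_{K_l,T}$ for some $l$ and some $T\in\mathbb N$. The data with quiescent solutions therefore form a meager set.

Take data outside this set. If (1) fails at $\theta_0=0$, then Proposition~\ref{prop:converge} gives (2). In case (1), $\limsup\Gamma>0$ is immediate. In case (2), it follows from Lemma~\ref{le:Taub}.

The translation $\theta\mapsto\theta+\pi$ is a homeomorphism of $\mathscr D$, so the same conclusions hold on a residual set for $\theta_0=\pi$. We let $\mathscr G$ be the intersection of the two residual sets.
\end{proof}

\section{Spike oscillations at the singular boundary}\label{se:spikes}
We now construct a solution for which the failure of locality can be described completely. For $\varpi>1$, Lim's spike solution \cite{Lim08} is the solution of \eqref{eq:system} with $Z=0$, $\epsilon=e^{-\tau}$, $\xi=e^\tau\theta$ and
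\begin{equation}\label{eq:Lim}
V=(1-\varpi\tanh\varpi\tau)\,\frac{1+iN\xi}{1-iN\xi},\qquad
W=iN\,\frac{1+iN\xi}{1-iN\xi},\qquad N=\varpi\sech\varpi\tau .
\end{equation}
Up to a constant factor, $e^{2U}=e^\tau N/(1+N^2\xi^2)$. Along $\xi=0$ this solution joins the Kasner states $1+\varpi$ and $1-\varpi$, and there $Xp=-2N^2$.

\subsection{Construction of an exact family}
The norm and the twist potential of $\partial_{y^1}$ define a wave map into the hyperbolic plane, and \eqref{eq:complex} is its equation. We require this map to be equivariant under the rotations of the plane.

Equivariant wave maps are familiar from the circular loop Gowdy solutions \cite{Chr91}. Isometries of this particular hyperbolic plane were used to generate inhomogeneous solutions in \cite{RW01,BM00,Lim08}. The point here is that equivariance is compatible with a nonzero twist. Since the rotations do not act on the spacetime by isometries, the resulting metrics are inhomogeneous.

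Consider the system
\begin{equation}\label{eq:ODE}
\begin{aligned}
\kappa'&=z\kappa-N_+^2+N_-^2,\qquad N_\pm'=(z-1\pm\kappa)N_\pm,\\
z'&=\big(2+z-\tfrac12\kappa^2-\tfrac12(N_+-N_-)^2\big)z .
\end{aligned}
\end{equation}

\begin{lemma}[Exact solutions]\label{le:exact}
Let $(\kappa,N_+,N_-,z)$ solve \eqref{eq:ODE} with $N_\pm,z>0$. Define $P(\tau)$ and the odd circle diffeomorphism $\phi(\tau,\cdot)$ by
\[
e^{2P}=\frac{N_+}{N_-},\qquad\tan\frac\phi2=e^P\tan\frac\theta2 .
\]
Then
\begin{equation}\label{eq:ansatz}
V=\kappa e^{i\phi},\qquad W=i(N_+-N_-)e^{i\phi},\qquad Z=z,\qquad\epsilon=2\sqrt{N_+N_-}
\end{equation}
is a real analytic solution of \eqref{eq:system} and \eqref{eq:constraint} with the required parities.
\end{lemma}

\begin{proof}
Put $N_d=N_+-N_-$ and $N_s=N_++N_-$, so that $b=\kappa\sin\phi$ and $a=N_d\cos\phi$. From \eqref{eq:ODE} we get $P'=\kappa$ and $\epsilon'=(z-1)\epsilon$. Differentiating the definition of $\phi$, with $\partial_\tau$ taken at fixed $\theta$, gives
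\[
\partial_\tau\phi=\kappa\sin\phi=b,\qquad
X\phi=2N_+\cos^2\tfrac\phi2+2N_-\sin^2\tfrac\phi2=N_s+a .
\]
Hence \eqref{eq:complex} reduces to $\kappa'=z\kappa-N_sN_d$ and $N_d'=(z-1)N_d+\kappa N_s$. Both follow from \eqref{eq:ODE}.

The equation for $Z$ holds because $E=\kappa^2+N_d^2$. The constraint holds because $XZ=0$ and $kp+ab=\operatorname{Re}(V\overline W)=0$. The parities follow from the oddness of $\phi$.
\end{proof}

\subsection{A heteroclinic cycle}
Write $(x_1,x_2,x_3)=(z,N_+,N_-)$, with indices modulo $3$. Then \eqref{eq:ODE} has the form $x_i'=\mu_ix_i$, and the points with $x=0$ and $\kappa=K$ are equilibria. When only one $x_i$ is nonzero, the system is explicitly solvable.
\begin{itemize}
\item If only $z\neq0$, then $(\kappa^2+2z+4)/\kappa$ is conserved. The orbit leaving $K\in(0,2)$ ends at $4/K$.
\item If only $N_+\neq0$, the orbit leaving $K=1+\varpi>1$ is $\kappa=1-\varpi\tanh\varpi\tau$, $N_+=\varpi\sech\varpi\tau$. It ends at $2-K$.
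\item If only $N_-\neq0$, then by symmetry the orbit leaving $K<-1$ ends at $-2-K$.
\end{itemize}
These orbits form a cycle $\mathcal C$:
\[
K_1=2\sqrt2-2\ \xrightarrow{\ z\ }\ K_2=2\sqrt2+2\ \xrightarrow{\ N_+\ }\ K_3=-2\sqrt2\ \xrightarrow{\ N_-\ }\ K_1 .
\]
The rates $\mu_i$ at its three vertices are
\[
\begin{array}{c|ccc}
&\mu_1&\mu_2&\mu_3\\\hline
K_1&4\sqrt2-4&2\sqrt2-3&1-2\sqrt2\\
K_2&-4\sqrt2-4&2\sqrt2+1&-2\sqrt2-3\\
K_3&-2&-2\sqrt2-1&2\sqrt2-1
\end{array}
\]
Thus at $K_i$ we have
\begin{equation}\label{eq:rates}
\mu_i>0,\qquad\mu_{i+1}<0,\qquad\mu_{i-1}<-1.1\,\mu_i .
\end{equation}
The next argument follows the pattern used for Bianchi models in \cite{LHWG11,Beg10}.

\begin{lemma}\label{le:cycle}
There is a solution of \eqref{eq:ODE} on $[0,\infty)$, with $N_\pm,z>0$, which runs through $\mathcal C$ infinitely often and has $\mathcal C$ as its $\omega$-limit set. It satisfies $\int_0^\tau z=o(\tau)$.
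\end{lemma}

\begin{proof}
\underline{Step 1. Transverse contraction.}
By \eqref{eq:rates}, we can choose small constants $c>0$ and $0<h\ll\rho$ such that, in each box
\[
B_i=\{|\kappa-K_i|\le\rho,\ \ 0\le x_1,x_2,x_3\le h\},
\]
we have $\mu_i\geq c$, $\mu_{i+1}\le-c\mu_i$ and $\mu_{i-1}\le-1.05\,\mu_i$. Let $\Sigma_i$ be the face $x_{i-1}=h$ of $B_i$. The cycle enters $B_i$ transversally through $\Sigma_i$.

Consider an orbit starting in $\Sigma_i$, with $\kappa$ close to its value on the cycle, and with $x_i=he^{-A}$ and $x_{i+1}=he^{-B}$. Inside the box each $x_j$ is exponentially monotone, and $|\kappa'|\le C|x|$. So $\kappa$ changes by $O(h)$, and the orbit leaves through $x_i=h$ with
\[
x_{i-1}\le he^{-1.05A},\qquad x_{i+1}\le he^{-B-cA}.
\]
If $A$ and $B$ are large, it then reaches $\Sigma_{i+1}$ in bounded time, during which $\log x_{i\pm1}$ change by bounded amounts. The new exponents satisfy
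\[
\tilde A\geq B+cA-C,\qquad\tilde B\geq1.05A-C .
\]
Hence, once $\min(A,B)$ is large, it grows by a fixed factor greater than one in each passage.

\underline{Step 2. The Kasner parameter.}
Define the \emph{label} of a point in $\Sigma_i$ as follows: set $x_i=x_{i+1}=0$, and take the value $K$ to which the resulting explicit orbit converges.

For any $h'\le h$, the total change of $\kappa$ during the part of a passage in which all $x_j\le h'$ is $O(h')$. The remaining parts have length bounded in terms of $h'$, and on them continuous dependence applies. Therefore, as $\min(A,B)\to\infty$, the label changes in one passage by the corresponding explicit map, up to an error which tends to zero uniformly. After three passages it changes by
\[
K\mapsto f(K)+o(1),\qquad f(K)=\frac4K-4 .
\]
Here $f(K_1)=K_1$ and $f'(K_1)<-5$.

\underline{Step 3. Shooting.}
Fix a small closed interval $I$ centered at $K_1$ on which $f'<-5$. Take an arc in $\Sigma_1$ on which $A=B$ is a large constant and the label runs through $I$.

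The return map sends the endpoints of the arc to points whose labels lie on opposite sides of $I$. So the arc has a closed subarc on which the label of the first return runs through $I$, from one endpoint to the other. By Step 1 we can repeat this indefinitely. The resulting nested arcs have a common point. All of its returns have labels $K^{(n)}\in I$, and $\min(A,B)\to\infty$ along its orbit.

The sequence $K^{(n)}$ is bounded, and $|K^{(n+1)}-K_1|\geq5|K^{(n)}-K_1|-o(1)$. Hence $K^{(n)}\to K_1$, and the $\omega$-limit set is $\mathcal C$. Each turn contributes a bounded amount to $\int z$, while the durations of the turns tend to infinity. This proves the last claim.
\end{proof}

\subsection{Precise behavior at the singular boundary}
\begin{theorem}[Spike oscillations]\label{thm:spikes}
There is a real analytic vacuum metric \eqref{eq:metric} on $(0,1]_t\times T^3$, with nonzero twist and inversion symmetry, which has the following properties.
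\begin{enumerate}
\item The functions $\bu$, $Z$ and $\vartheta$ are bounded, and $\epsilon=e^{-\tau+o(\tau)}$. In particular, $\theta$ converges along every causal curve on which $\tau\to\infty$.
\item Along $\theta=0$ the solution runs infinitely often through the Kasner states $K_1,K_2,K_3$. Along $\theta=\pi$ it runs infinitely often through $-K_1,-K_2,-K_3$.
\item For $\theta_0\in\{0,\pi\}$ there are times $\tau_j\to\infty$ such that $(V,W,Z)(\tau_j+\tau,\xi)$ converges in $C^\infty_{\mathrm{loc}}(\mathbb R^2)$ to Lim's solution \eqref{eq:Lim}. Its parameter is $\varpi=2\sqrt2+1$ for $\theta_0=0$, and $\varpi=2\sqrt2-1$ for $\theta_0=\pi$. In particular,
\[
\limsup_{\tau\to\infty}|Xp(\tau,\theta_0)|\geq2\varpi^2 .
\]
\item For every $\theta_0\notin\{0,\pi\}$, the solution is local at $\theta_0$, and $\bu(\tau,\theta_0)$ has no limit.
\end{enumerate}
\end{theorem}

\begin{proof}
We apply Lemma~\ref{le:exact} to the orbit of Lemma~\ref{le:cycle}. This orbit is bounded, and $\epsilon'=(z-1)\epsilon$ with $\int_0^\tau z=o(\tau)$. Causal curves satisfy $|\mathrm d\theta/\mathrm d\tau|\le\epsilon$. This proves (1).

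At $\theta=0$ we have $\bu=(\kappa,0,N_+-N_-,0)$, which gives (2) there. For (3), choose $\tau_j$ so that the translated orbits converge to the explicit orbit from $K_2$ to $K_3$. Then, together with all $\tau$-derivatives and locally uniformly,
\[
\kappa\to1-\varpi\tanh\varpi\tau,\qquad N_+\to N,\qquad N_-,\,z,\,\epsilon\to0,
\]
with $\varpi=K_2-1$. Since $\theta=\epsilon\xi$ and $e^P=2N_+/\epsilon$, we obtain
\[
\tan\frac\phi2=N_+\cdot\frac2\epsilon\tan\frac{\epsilon\xi}2\longrightarrow N\xi\qquad\text{in }C^\infty_{\mathrm{loc}}(\mathbb R^2).
\]
Thus $e^{i\phi}\to(1+iN\xi)/(1-iN\xi)$, and \eqref{eq:ansatz} converges to \eqref{eq:Lim}.

The translation $\theta\mapsto\theta+\pi$ acts on the family \eqref{eq:ansatz} by $(\kappa,N_+,N_-)\mapsto(-\kappa,N_-,N_+)$. This gives (2) and (3) at $\theta_0=\pi$, where the spike comes from the orbit joining $K_3$ to $K_1$ and $\varpi=-K_3-1$.

For (4), the definition of $\phi$ gives
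\[
X\phi=\frac{\epsilon}{e^{-P}\cos^2\frac\theta2+e^{P}\sin^2\frac\theta2}\le\frac{\epsilon}{|\sin\theta|}.
\]
The region $|\xi|\le2$ around $\theta_0$ is the arc $|\theta-\theta_0|\le2\epsilon$, and $|X\bu|\le C\,X\phi$. Hence $\Gamma_{\theta_0}\to0$ if $\sin\theta_0\neq0$. Finally, $|V|=|\kappa|$ accumulates at both $K_1$ and $K_2$, so $\bu(\tau,\theta_0)$ does not converge.
\end{proof}

\begin{remark}
Locality fails at $\theta=0$ and $\theta=\pi$ for every non-flat member of the family \eqref{eq:ansatz}. By symmetry it suffices to consider $\theta=0$. If the solution were local there, then Proposition~\ref{prop:converge} and Lemmas~\ref{le:Taub} and~\ref{le:regularity} would give $\kappa\to K$ with $|K|\geq2$, $z\to0$ and $N_+-N_-\to0$. But then, by \eqref{eq:ODE}, one of $N_\pm$ tends to infinity and the other tends to zero.
\end{remark}

\end{document}
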